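\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\SO}{\mathrm{SO}(3)}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\dom}{\partial_\omega}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand\bList{\begin{list}{}{\leftmargin2em\labelwidth1.5em
\labelsep.5em\topsep.3ex\itemsep0ex}}
\newcommand\eList{\end{list}}

\title{\bf Failure of the global dichotomy\\
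for quasi-periodic systems in SU(2)\\
with three or more frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Linear quasi-periodic systems in $\SU$ with two frequencies have a global
classification: for almost every frequency vector, a smooth system is either
almost reducible or has a smooth invariant direction field. It has not been
known whether this dichotomy holds with more frequencies. We show that it fails
for every number $k\ge3$ of frequencies and every Diophantine frequency vector.
We give an explicit real-analytic system which is not almost reducible and whose
flow on $\T^k\times\SU$ is minimal. We also show that systems outside both
classes occur in the generic members of an open set of one-parameter families,
because the almost reducible systems carry a locally constant winding invariant.
Finally, we use the description of reducibility by commuting lifts of the
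generators of the torus and by their phases to show that no
extension of a linear flow by a compact, connected, non-abelian Lie group is
cohomology free.
\end{abstract}

\section{Introduction}

\subsection{Quasi-periodic systems in SU(2)}

The reconstruction of a quasi-periodic motion in the presence of an $\SU$
symmetry leads to a linear system
\begin{equation}\label{sys}
  \dot\theta=\om\,,\qquad \dot g=a(\theta)\,g\,,\qquad
  (\theta,g)\in\T^k\times\SU\,,
\end{equation}
with $\om\in\R^k$ and $a:\T^k\to\su$ smooth. The system is {\it reducible} if a
quasi-periodic change of variables makes $a$ constant, and {\it almost
reducible} if such changes bring it arbitrarily close to constants.

The local theory is well understood for any $k$. If $\om$ is Diophantine, systems
close to constants are almost reducible, although they need not be reducible
\cite{E1,E2,K1}.

A global theory is available for $k=2$, where the return map of (\ref{sys}) is a
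cocycle over a rotation of the circle. By the work of Krikorian \cite{K2},
Fr\k{a}czek \cite{Fr} and Karaliolios \cite{Ka1}, for a full measure set of
rotations there are only two possibilities. Either the cocycle is almost
reducible, or it is smoothly conjugate to a normal form with values in a circle
subgroup. In the second case the system has a smooth invariant direction field.
We call this alternative the {\it global dichotomy}. A classification of analytic
cocycles in $\SO$ over rotations of the circle is given in \cite{HPZ}.

The situation is different if $k\ge3$. The proofs just quoted rely on
renormalization by continued fractions, and, to our knowledge, whether the
dichotomy itself extends has remained open. For instance, the global result of
\cite{Ka2} assumes the convergence of a renormalization scheme. Some topological
obstructions are known. A cocycle $\T^3\to\SU$ of nonzero mapping degree is
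evidently not almost reducible, and obstructions related to homotopy classes of
cocycles or to Chern classes of bundles are studied in \cite{DK,Az}. However,
the systems (\ref{sys}) live on a trivial bundle and form a vector space, so each
of them can be deformed to a constant.

\subsection{Our results}

We answer the question in the negative, for all $k\ge3$ and all Diophantine
$\om$.

Our examples can be compared with an idea of Fass\`o, Garc\'{\i}a-Naranjo and Giacobbe
\cite{FGG}. They describe reducibility through commuting invariant lifts of the
generators of $\T^k$, and apply the theory of periodic orbits to these lifts
instead of to the flow. The monodromies of the lifts, called {\it phases},
commute, and their conjugacy classes do not depend on the base point. By contrast,
in a system with a suitable reversing symmetry, the
monodromy along certain almost closed orbits can be computed exactly, and it is
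close to $1$ on some of them and to $-1$ on others with the same return time.

This gives an infinite-dimensional affine space of systems, with an explicit
analytic member, none of which is almost reducible. A parity argument, which
needs three angles, shows that all of them are minimal (Theorem~\ref{th1}).

The failure of the dichotomy does not depend on the symmetry. Lifts and phases
determine a trivialization of the phase space \cite{FGG}. We show that the
winding of this trivialization extends to a locally constant invariant of almost
reducible systems, and that a generic path between two values of the invariant
meets a system which is in neither class (Theorem~\ref{th2}).

Finally, the absence of the dichotomy affects questions that have been treated
through it. One of them is the Herman--Katok conjecture for cocycles in compact
groups. For non-abelian groups we settle it directly, for any number of
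frequencies, by constructing commuting lifts (Theorem~\ref{th3}).

\subsection{Comments}

Several ingredients come from elsewhere. The winding invariant appears in the
physics literature: Long, Crowley and Chandran \cite{LCC} use it to label the
localized phases of quasi-periodically driven quantum systems, including a qubit
driven by three tones. That the jump of a topological invariant forces
delocalization is the mechanism of \cite{GKS} for random operators. The map $J$
below is the usual lattice Dirac map, and our parity argument is the one known
for insulators with inversion symmetry \cite{HPB}. Palindromic orbits were used
against localization in \cite{JS}. Lemma~\ref{l:kam} is a version of the KAM
scheme of \cite{E1,K1}, and the decay estimate in Lemma~\ref{l:cone} follows the
method of \cite{ILR}. We prove all these facts in the form in which we use them.

One question is left open. For $k=2$ the two classes are distinguished by the
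{\it degree}, that is, by the linear growth rate of the derivative of the flow.
Our examples show that at least one of the two implications `zero degree implies
almost reducibility' and `nonzero degree implies an invariant direction field'
is false for $k\ge3$. We do not determine which one, nor whether the examples are
ergodic.

\section{Non-reducibility theorems}

\subsection{Statements}\label{s:stat}

We identify $\SU$ with the unit quaternions and $\su$ with the imaginary ones,
with basis $\mathbf e_1,\mathbf e_2,\mathbf e_3$ and unit sphere $S^2$.
Quaternions are regarded as complex $2\times2$ matrices, and $|\cdot|$ is the
operator norm. We write $\T^k=\R^k/\Z^k$ and $\dom=\sum_i\om_i\partial_{\theta_i}$.

The vector $\om$ is fixed and {\it nonresonant}: $m\cdot\om\ne0$ for all nonzero
$m\in\Z^k$. It is {\it Diophantine}, with exponent $\tau\ge1$, if
$|m\cdot\om|\ge\gamma|m|^{-\tau}$ for these $m$ and some $\gamma>0$. A {\it
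system} is an element $a$ of $C^\infty(\T^k,\su)$. Its flow is
$(\theta,g)\mapsto(\theta+t\om,A_t(\theta)g)$. We set
$$
  \Lambda(T)=\sup_{|t|\le T}\Lip(A_t)\,,\qquad
  \delta(T)=\max_{\theta\in\T^k}\,\min_{|t|\le T}\dist(\theta,t\om)\,.
$$
By nonresonance, $\delta(T)\to0$ as $T\to\infty$.

A {\it gauge transformation} is a smooth map $B:\R^k\to\SU$ with
$B(\theta+m)=\pm B(\theta)$ for $m\in\Z^k$. It acts on systems by
$$
  B\cdot a=(\dom B)B^{-1}+BaB^{-1}\,,
$$
and changes $A_t(\theta)$ into $B(\theta+t\om)A_t(\theta)B(\theta)^{-1}$. The
system $a$ is {\it almost reducible} if there are gauge transformations $B_j$ and
constants $c_j\in\su$ such that $B_j\cdot a-c_j\to0$ in $C^\infty$. An {\it
invariant direction field} is a map $n:\T^k\to S^2$ such that
$n(\theta+t\om)=\Ad_{A_t(\theta)}n(\theta)$ for all $t,\theta$.

For $k\ge3$ define
$$
  q(\theta)=-2+\sum_{i=1}^3\big(\cos2\pi\theta_i+\mathbf e_i\sin2\pi\theta_i\big)
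  \,,\qquad J=q/|q|\,.
$$
The function $q$ has no zeros and $J(-\theta)=J(\theta)^{-1}$. Let $\cS$ be the
set of systems that satisfy
\begin{equation}\label{sym}
  a=J\cdot\check a\,,\qquad\text{where}\quad \check a(\theta)=-a(-\theta)\,.
\end{equation}
The map $a\mapsto J\cdot\check a$ is an affine involution. Hence $\cS$ is an
affine space, which contains $\frac12(b+J\cdot\check b)$ for every system $b$.
The choice $b=0$ gives the analytic system
\begin{equation}\label{example}
  a_*=\frac12(\dom J)J^{-1}=\frac{\mathrm{Im}\big((\dom q)\,\bar q\big)}{2|q|^2}\,.
\end{equation}

\begin{theorem}\label{th1}
Let $k\ge3$, let $\om$ be nonresonant and let $a\in\cS$. Then:
\bList
\item[i.] The flow of $a$ on $\T^k\times\SU$ is minimal, and $a$ has no
continuous invariant direction field.
\item[ii.] $2\Lambda(2T)\ge\delta(T)^{-1}-\Lip(J)$ for all $T>0$.
\item[iii.] If $\om$ is Diophantine with exponent $\tau$, then $a$ is not almost
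reducible, and for each $\beta<1/\tau$ one has $\Lambda(T)\ge T^\beta$ for all
large $T$.
\eList
\end{theorem}

A gauge transformation $B$ defines a map $\Ad_B:\T^k\to\SO$. Its {\it winding}
$w(B)\in H^3(\T^k;\R)$ is the pull-back of a fixed generator of $H^3(\SO;\R)$.
Since $\SO$ has no real cohomology in degrees one and two,
$w(BB')=w(B)+w(B')$. Moreover, $w(B)=0$ if $\Ad_B$ is null-homotopic or is not
surjective. On the other hand $w(J)\ne0$: as a map $\T^3\to\SU$, $J$ takes the
value $1$ only at $\theta=0$, where its differential is invertible.

\begin{theorem}\label{th2}
Let $k\ge3$ and let $\om$ be Diophantine.
\bList
\item[i.] There is an open set $\cU$ of systems, invariant under gauge
transformations and containing all almost reducible systems, and a locally
constant map $W:\cU\to H^3(\T^k;\R)$ which vanishes on constants and satisfies
$W(B\cdot a)=W(a)+w(B)$. In particular, the set of almost reducible systems has
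infinitely many connected components.
\item[ii.] Consider the nonempty open set of smooth families $(a_u)_{u\in[0,1]}$
such that $a_0,a_1\in\cU$ and $W(a_0)\ne W(a_1)$. Every family in a residual
subset of it contains a system which is not almost reducible and has no smooth
invariant direction field.
\eList
\end{theorem}

The topology on families is that of $C^\infty([0,1]\times\T^k,\su)$. The proofs
are given in Section~\ref{s:proofs}.

\subsection{Comments on Theorem 1}

Statements i.\ and ii.\ need no arithmetic condition beyond nonresonance. Almost
every $\om$ is Diophantine with every exponent $\tau>k-1$, and for such $\om$
the growth in iii.\ holds for all $\beta<1/(k-1)$.

The theorem can also be read in discrete time. The return map of $a_*$ to the
section $\theta_k=0$ is an analytic cocycle on $\T^{k-1}\times\SU$, homotopic to
a constant. It is minimal, so it is not continuously conjugate to a cocycle with
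values in a proper closed subgroup. For Diophantine $\om$ it is not almost
reducible either. Indeed, a cocycle $e^ce^{F(x)}$ with small $F$ is the return
map of a system close to a constant: interpolate with $e^{uc}e^{\chi(u)F(x)}$,
$0\le u\le1$, where $\chi$ is a smooth step function. Lemma~\ref{l:slow} below
would then bound the growth of the iterates, in contradiction with iii. Thus the
dichotomy already fails on $\T^2\times\SU$, over every Diophantine translation.

\subsection{Comments on Theorem 2}

By statement i., {\it every} continuous path between almost reducible systems
with different invariants contains a system which is not almost reducible. So
the complement of the almost reducible systems separates the space. Statement
ii.\ adds that the second class of the dichotomy is too thin to account for this
separation. There is no analogue of $W$ for $k=2$, because $H^3(\T^2;\R)=0$.

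\section{Comparison with commuting lifts}

\subsection{Lifts, phases and the cohomological equation}

Suppose, as in \cite{FGG}, that the generators $\partial_{\theta_i}$ have
commuting, right-invariant lifts $S_i$, and that $\sum_i\om_iS_i$ is the vector
field (\ref{sys}). The lifts generate an action
$(\theta,g)\mapsto(\theta+x,C_x(\theta)g)$ of $\R^k$, whose phases are the maps
$C_m$ with $m\in\Z^k$. Commutativity gives
\begin{equation}\label{phases}
  C_m(\theta+x)=C_x(\theta)\,C_m(\theta)\,C_x(\theta)^{-1}\,.
\end{equation}
If $t\om$ is close to $m$, then $A_t=C_{t\om}$ is uniformly close to $C_m$. So
$A_t$ cannot be close to $1$ at one point and to $-1$ at another.

When there are no lifts, (\ref{phases}) still holds approximately along the flow
itself, whose orbits are dense. The error is of order $\Lambda\delta$. The same
quantities appear in statement ii.\ of Theorem~\ref{th1}. When the lifts exist, they and
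the logarithms of their phases give the reducing transformation
\cite[Lemma 2]{FGG}, and the invariant $W$ is the winding of that transformation.

Lifts can also be produced by the cohomological equation. A vector field $X$ on
a closed manifold is {\it cohomology free} if every smooth function has the form
$Xf+\mathrm{const}$ with $f$ smooth. Herman and Katok conjectured that the
Diophantine linear flows, and the Diophantine translations in the case of
diffeomorphisms, are the only examples; see \cite{Fo,Ka3}. Cocycles in compact
groups are a natural test, since some of them have the volume as their only
invariant distribution \cite{AFK}. Karaliolios \cite{Ka3} verified the conjecture
for cocycles in the almost reducible regime and, through the global theory, for
all cocycles over recurrent Diophantine rotations of the circle. By
Theorem~\ref{th1}, that route is not available with more frequencies.

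\begin{theorem}\label{th3}
Let $G$ be a compact, connected, non-abelian Lie group and $\cR$ a principal
$G$-bundle over $\T^k$, $k\ge1$. No $G$-invariant vector field on $\cR$ that
projects to a linear flow is cohomology free.
\end{theorem}

The suspension of a cohomology free diffeomorphism is cohomology free. Hence no
smooth cocycle on $\T^d\times G$ over a translation is cohomology free, for any
$d$.

\subsection{Examples}

{\it Example 1.} Let $\om$ be Diophantine and $a_u=u\,(\dom J)J^{-1}$,
$0\le u\le1$. The end points $a_0=0$ and $a_1=J\cdot0$ are reducible, with
invariants $0$ and $w(J)$. Theorem~\ref{th2} predicts a transition on this
segment. The involution $a\mapsto J\cdot\check a$ exchanges $a_u$ and $a_{1-u}$,
and Theorem~\ref{th1} locates a transition at the midpoint, which is $a_*$.

\vskip2mm\noindent
{\it Example 2.} Restricting $J$ to $\theta_3=0$ gives an analogue of $\cS$ with
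$k=2$. The proofs of statements ii.\ and iii.\ of Theorem~\ref{th1} still apply,
but the parity argument of Lemma~\ref{l:parity} does not. For almost every $\om$
these systems therefore belong to the second class of the dichotomy. It is the
third angle that excludes this possibility.

\section{Proof of the theorems}\label{s:proofs}

\subsection{Phases of almost closed orbits}

\begin{lemma}\label{l:dense}
If $\om$ is Diophantine with exponent $\tau$ and $0<\beta<1/\tau$, then
$\delta(T)\le T^{-\beta}$ for all large $T$.
\end{lemma}

\begin{proof}
Let $f$ on $\R^k$ and $\chi$ on $\R$ be smooth, nonnegative, of integral one and
supported in the unit balls. Let $f_r$ be the periodization of $r^{-k}f(\cdot/r)$,
with $r=T^{-\beta}$. Then
$$
  \frac1T\int\chi(t/T)f_r(\theta-t\om)\,dt
  =\sum_{m\in\Z^k}\hat f(rm)\,\hat\chi(Tm\cdot\om)\,e^{2\pi im\cdot\theta}\,.
$$
The term $m=0$ equals one. For any $N$, the sum of the others is bounded by
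$C_NT^{-N}\sum_m|\hat f(rm)|\,|m|^{N\tau}\le C_N'T^{-N}r^{-N\tau-k}$. This tends
to zero if $\beta(\tau+k/N)<1$. So, for large $T$, the integral is positive for
every $\theta$.
\end{proof}

Let now $a\in\cS$. The flow of $\check a$ is given by $A_{-t}(-\theta)$, so
(\ref{sym}) means that
\begin{equation}\label{rev}
  A_t(\theta)\,J(\theta)=J(\theta+t\om)\,A_{-t}(-\theta)\,.
\end{equation}
We call {\it half-periods} the points $h\in\T^k$ with $h=-h$. At these points
\begin{equation}\label{signs}
  J(h)=1\ \text{ if } h_1=h_2=h_3=0\,,\qquad J(h)=-1\ \text{ otherwise}\,.
\end{equation}

\begin{lemma}\label{l:phases}
Let $a\in\cS$, $T>0$ and $\delta=\delta(T)$. There are a time $|t|\le2T$ and
points $\theta,\theta'$ with $\dist(\theta,\theta')\le2\delta$ such that
$|A_t(\theta)-A_t(\theta')|\ge1-\delta\,\Lip(J)$.
\end{lemma}

\begin{proof}
If $h$ is a half-period then $J(h)$ is central, and (\ref{rev}) gives
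\begin{equation}\label{exact}
  A_{2t}(h-t\om)=A_t(h)A_{-t}(h)^{-1}=J(h)\,J(h+t\om)\,.
\end{equation}
Take $p=(\frac12,0,\ldots,0)$, $h^+=(0,\frac12,0,\ldots,0)$ and $h^-=0$. By
(\ref{signs}), $J(h^\pm)J(h^\pm+p)=\pm1$. Choose $|t|\le T$ with
$\dist(t\om,p)\le\delta$ and put $\theta^\pm=h^\pm-t\om$. Then
$\dist(2t\om,0)\le2\delta$ and, by (\ref{exact}),
$$
  |A_{2t}(\theta^\pm)\mp1|\le\delta\,\Lip(J)\,.
$$
Choose next $|t'|\le T$ with $\dist(\theta^++t'\om,\theta^-)\le\delta$. The flow
property gives the following substitute for (\ref{phases}):
$$
  A_{2t}(\theta^++t'\om)
  =A_{t'}(\theta^++2t\om)\,A_{2t}(\theta^+)\,A_{t'}(\theta^+)^{-1}\,.
$$
Comparing the right hand side with $1$ and the left hand side with $-1$, we get
$$
  2\le2\delta\,\Lip(J)+|A_{t'}(\theta^++2t\om)-A_{t'}(\theta^+)|
  +|A_{2t}(\theta^++t'\om)-A_{2t}(\theta^-)|\,.
$$
One of the last two terms is at least $1-\delta\,\Lip(J)$.
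\end{proof}

\subsection{Systems close to constants}\label{s:kam}

In this section $\om$ is Diophantine and $s=64\tau$. For matrix-valued functions
let $|f|_r=\sum_m(1+|m|)^r|\hat f(m)|$. We use the standard inequalities
$$
  |fg|_0\le|f|_0|g|_0\,,\qquad |fg|_s\le C\big(|f|_s|g|_0+|f|_0|g|_s\big)\,,
  \qquad |f|_1\le|f|_0^{1-1/s}|f|_s^{1/s}\,,
$$
and $|e^Y-1|_r\le C|Y|_r$ for $r=0,s$ and $|Y|_0\le1$. Note that
$\Lip(BB')\le\Lip(B)+\Lip(B')$ for maps with values in $\SU$.

\begin{lemma}\label{l:kam}
There are $\eps_0\in(0,1)$ and $C$ with the following property. Let $c\in\su$,
$|f|_s<\eps_0$ and $\eps_j=\eps_0^{(3/2)^j}$. Then there are gauge
transformations $B_j$ and constants $c_j\in\su$ such that
$B_j\cdot(c+f)=c_j+f_j$ and
$$
  |f_j|_0\le\eps_j\,,\qquad |f_j|_s\le\eps_j^{-9/4}\,,\qquad
  \Lip(B_j)\le C\eps_j^{-1/(16\tau)}\,,\qquad w(B_j)=0\,.
$$
\end{lemma}

\begin{proof}
Start from $B_0=1$. To pass from $j$ to $j+1$ write $\eps=\eps_j$ and
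$$
  N=\eps^{-4/s}=\eps^{-1/(16\tau)}\,,\qquad \eta=\tfrac12\gamma(2N)^{-\tau}\,,
$$
so that $\eta^{-1}\le C\eps^{-1/16}$. Constants $C$ depend only on
$k,\gamma,\tau$. After a constant conjugation, $c_j=\diag(i\pi\rho,-i\pi\rho)$.

If $|m\cdot\om-\rho|\ge\eta$ for all $|m|\le N$, put $p=0$ and $N'=N$. Otherwise
choose $p\in\Z^k$ with $|p|\le N$ and $|p\cdot\om-\rho|<\eta$, and put $N'=2N$.
Let $E=\diag(e^{-i\pi p\cdot\theta},e^{i\pi p\cdot\theta})$. Then
$E\cdot(c_j+f_j)=\tilde c+\tilde f$, where
$\tilde c=\diag(i\pi\tilde\rho,-i\pi\tilde\rho)$, $\tilde\rho=\rho-p\cdot\om$ and
$\tilde f=Ef_jE^{-1}$. In both cases
\begin{equation}\label{div}
  |m\cdot\om|\ge\eta\,,\quad|m\cdot\om\pm\tilde\rho|\ge\eta
  \qquad\text{for } 0<|m|\le N'\,.
\end{equation}
The Fourier modes of $\tilde f$ are those of $f_j$, shifted by $0$ or $\pm p$.
Hence $|\tilde f|_0\le C\eps$ and
$|\tilde f|_s\le C(|f_j|_s+N^s\eps)\le C\eps^{-3}$.

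Write $\tilde f=f^0+f^\flat+f^\sharp$, where the three terms collect the modes
$m=0$, $0<|m|\le N'$ and $|m|>N'$. Only modes of $f_j$ with $|m|>N$ contribute to
$f^\sharp$, so
$$
  |f^\sharp|_0\le CN^{-s}|f_j|_s\le C\eps^{7/4}\,.
$$
By (\ref{div}), the equation $\dom Y+[Y,\tilde c]=-f^\flat$ has a unique solution
with modes $0<|m|\le N'$. It takes values in $\su$ and satisfies
$|Y|_0\le C\eps^{15/16}$ and $|Y|_s\le C\eps^{-49/16}$. Since
$e^Y\!\cdot\tilde c-\tilde c=\int_0^1\Ad_{e^{uY}}(\dom Y+[Y,\tilde c])\,du$, we
have
$$
  e^Y\!\cdot(\tilde c+\tilde f)=(\tilde c+f^0)+f^\sharp+Q\,,\qquad
  Q=(\Ad_{e^Y}-1)\tilde f-\int_0^1(\Ad_{e^{uY}}-1)f^\flat\,du\,.
$$
Here $|Q|_0\le C\eps^{31/16}$ and $|Q|_s\le C\eps^{-33/16}$. Put
$c_{j+1}=\tilde c+f^0$ and $f_{j+1}=f^\sharp+Q$. If $\eps_0$ is small enough,
$$
  |f_{j+1}|_0\le C\eps^{7/4}\le\eps_{j+1}\,,\qquad
  |f_{j+1}|_s\le C\eps^{-3}\le\eps^{-27/8}=\eps_{j+1}^{-9/4}\,.
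$$
The constant conjugation, $E$ and $e^Y$ have zero winding, and Lipschitz
constants at most $CN$. For small $\eps_0$ the number $N$ at least doubles at
each step. This gives the last two properties of $B_j$.
\end{proof}

We define $\cU$ as the set of systems $a$ for which there is a gauge
transformation $B$ such that
\begin{equation}\label{U}
  B\cdot a=c+f\,,\qquad c\in\su\,,\quad|f|_s<\eps_0\,.
\end{equation}
This set is open, is invariant under gauge transformations and contains all
almost reducible systems.

\begin{lemma}\label{l:slow}
If $a\in\cU$, then $\Lambda(T)=O(T^{3/(16\tau)})$ as $T\to\infty$.
\end{lemma}

\begin{proof}
A gauge transformation $B$ changes $\Lambda(T)$ by at most $2\,\Lip(B)$, so we
may assume that Lemma~\ref{l:kam} applies to $a$. By interpolation,
$|f_j|_1\le\eps_j^{1/2}$. By Duhamel's formula and unitarity, the time-$t$
solution of $c_j+f_j$ has Lipschitz constant at most $C|t|\eps_j^{1/2}$. Thus
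$$
  \Lambda(T)\le C\big(\eps_j^{-1/(16\tau)}+T\eps_j^{1/2}\big)
  \qquad\text{for all } j\,.
$$
Take the first $j$ with $\eps_j\le T^{-2}$. For large $T$ we have $j\ge1$, and
therefore $\eps_j>T^{-3}$.
\end{proof}

\subsection{Proof of Theorem 1}

Statement ii.\ follows at once from Lemma~\ref{l:phases}. Together with
Lemma~\ref{l:dense} it gives the lower bound in iii. This bound is incompatible
with Lemma~\ref{l:slow}, so $a\notin\cU$ and iii.\ is proved. For statement i.\
we need to exclude unoriented direction fields as well.

\begin{lemma}\label{l:parity}
If $a\in\cS$, there is no continuous field $\ell$ of real lines in $\su$ such
that $\ell(\theta+t\om)=\Ad_{A_t(\theta)}\ell(\theta)$ for all $t,\theta$.
\end{lemma}

\begin{proof}
Assume that $\ell$ exists. By (\ref{rev}), the field
$\ell'(\theta)=\Ad_{J(\theta)}\ell(-\theta)$ is also invariant. The angle between
$\ell$ and $\ell'$ is then a continuous function which is constant along the
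linear flow, and it vanishes at $\theta=0$. Hence $\ell'=\ell$.

Let $n:\R^k\to S^2$ be a continuous map that spans $\ell$. For each $m\in\Z^k$,
$n(\theta+m)=\pm n(\theta)$ with a sign independent of $\theta$. By continuity
and evaluation at $\theta=0$,
\begin{equation}\label{even}
  n(\theta)=\Ad_{J(\theta)}n(-\theta)\qquad\text{for all }\theta\in\R^k\,.
\end{equation}
At $\theta=m/2$ this gives $n(m/2)=n(-m/2)$. So all the signs are positive and
$n$ is defined on $\T^k$.

Let $L_\theta\subset\C^2$ be the eigenline of $n(\theta)$ with eigenvalue $i$. By
(\ref{even}), $J(\theta)$ maps $L_{-\theta}$ onto $L_\theta$. This defines a
unitary involution of the line bundle $L$, which covers $\theta\mapsto-\theta$
and acts at each half-period by the sign (\ref{signs}).

Restrict $L$ to the two tori $\{(x,0,0,\ldots,0)\}$ and
$\{(x,\frac12,0,\ldots,0)\}$, $x\in\T^2$. Both are invariant under
$\theta\mapsto-\theta$. The two embeddings of $\T^2$ are homotopic, so the two
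restrictions are isomorphic as Hermitian line bundles. We thus get two
involutions of one line bundle over $\T^2$. Their ratio is a continuous function
$\zeta:\T^2\to\mathrm U(1)$ with $\zeta(x)\zeta(-x)=1$. By (\ref{signs}),
$\zeta=-1$ at $x=0$, and $\zeta=1$ at the other three half-periods of $\T^2$.

Write $\zeta(x)=\exp2\pi i(m\cdot x+\psi(x))$, with $m\in\Z^2$ and $\psi$
continuous and periodic. Then $\psi(x)+\psi(-x)$ is a constant integer $l$, and
$\zeta(h)=(-1)^{2m\cdot h+l}$ at each half-period $h$. The product of these four
values is $1$, which is a contradiction.
\end{proof}

It remains to prove minimality. Let $\mathcal M$ be a minimal set, and $K$ the
closed subgroup of those right translations that preserve it. Right translations
permute the minimal sets, so $\mathcal M$ meets each fiber in exactly one coset
$gK$. Thus $\mathcal M$ defines an invariant map $\sigma:\T^k\to\SU/K$, which is
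continuous because its graph is closed. If $K\ne\SU$, then $K$ has dimension one
or zero.

If $K$ has dimension one, with Lie algebra $\mathfrak k$, then
$\ell=\Ad_\sigma\mathfrak k$ contradicts Lemma~\ref{l:parity}.

If $K$ is finite, lift $\sigma$ to a continuous map $y:\R^k\to\SU$. This map is
periodic with respect to a sublattice of finite index, hence uniformly
continuous. Invariance and continuity in $t$ give
$A_t(\theta)=y(\theta+t\om)y(\theta)^{-1}$. So the maps $A_t$, $t\in\R$, are
equicontinuous. This contradicts Lemma~\ref{l:phases}, because $\delta(T)\to0$.

Hence $K=\SU$ and $\mathcal M=\T^k\times\SU$. This completes the proof of
Theorem~\ref{th1}.

\subsection{Proof of Theorem 3}

Assume that $X$ is cohomology free. Averaging over the center of $G$ shows that
the field induced on the quotient by the center is cohomology free too. So we may
assume that $G$ is semisimple and nontrivial. The flow preserves the measure
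given by Lebesgue measure on the base and Haar measure on the fibers. The time
averages of each smooth function converge uniformly to its mean, so the flow is
minimal. It follows that $X$ is a bijection of the space of smooth functions of
zero mean.

The $G$-invariant vertical vector fields $V$ correspond to the equivariant maps
$F:\cR\to\mathfrak g$, and $[X,V]$ corresponds to $XF$. Equivariant maps have
zero mean, because $\Ad$ has no nonzero fixed vector. If $F'$ is equivariant, the
solution of zero mean of $XF=F'$ is unique, hence equivariant. Therefore
$V\mapsto[X,V]$ is a bijection of the space of invariant vertical fields.

Choose invariant lifts $Y_i$ of the generators $\partial_{\theta_i}$. The fields
$[X,Y_i]$ are invariant and vertical, so $[X,Y_i]=[X,V_i]$ for suitable invariant
vertical fields $V_i$. The lifts $S_i=Y_i-V_i$ commute with $X$. The fields
$[S_i,S_j]$ and $X-\sum_i\om_iS_i$ are invariant and vertical, and commute with
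$X$. Hence they vanish.

The $S_i$ thus generate an action $\Phi$ of $\R^k$ which contains the flow. Fix
$p\in\cR$. The phases $\gamma_i\in G$, defined by $\Phi_{e_i}(p)=p\gamma_i$,
commute, as in \cite[Lemma 1]{FGG}. Let $\Gamma$ be the closed abelian subgroup
that they generate. The set $\Phi_{[0,1]^k}(p\Gamma)$ is compact and invariant,
and it meets the fiber of $p$ in $p\Gamma$. Minimality forces $\Gamma=G$, which
is a contradiction.

\subsection{Proof of Theorem 2}

For $a\in\cU$ we set $W(a)=-w(B)$, with $B$ as in (\ref{U}). The next lemma shows
that this does not depend on the choice of $B$.

\begin{lemma}\label{l:wind}
If $D\cdot(c+f)=c'+f'$, where $c,c'$ are constant and $|f|_s,|f'|_s<\eps_0$, then
$w(D)=0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:kam} to both systems, and let $D_j=B'_jDB_j^{-1}$. Then
$D_j\cdot(c_j+f_j)=c'_j+f'_j$, $w(D_j)=w(D)$ and
$\Lip(D_j)=O(\eps_j^{-1/(16\tau)})$. For $|t|\le T=\eps_j^{-1/2}$, Duhamel's
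formula gives
$$
  \big|D_j(t\om)-e^{tc'_j}D_j(0)e^{-tc_j}\big|\le2\eps_j^{1/2}\,.
$$
Choose $v,v'\in S^2$ which commute with $c_j$ and $c'_j$ respectively, and define
$\phi(\theta)=\langle\Ad_{D_j(\theta)}v,v'\rangle$ on $\T^k$. Then
$\phi(t\om)-\phi(0)=O(\eps_j^{1/2})$ for $|t|\le T$. By Lemma~\ref{l:dense},
$\delta(T)\le\eps_j^{1/(4\tau)}$ for large $j$. So the oscillation of $\phi$ on
$\T^k$ is $O(\eps_j^{1/2}+\eps_j^{3/(16\tau)})$, which tends to zero. If
$\Ad_{D_j}$ were onto $\SO$, $\phi$ would take both values $\pm1$. Hence
$w(D_j)=0$ for large $j$.
\end{proof}

The same $B$ satisfies (\ref{U}) in a neighborhood of $a$, so $W$ is locally
constant. The transformation rule follows from the additivity of $w$. The
reducible systems $J^l\cdot0$, $l\in\Z$, have the distinct invariants $l\,w(J)$.
This proves statement i.

Every family considered in statement ii.\ leaves $\cU$. Suppose that a system $a$
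has a smooth invariant direction field $n$, and let $L$ be the bundle of the
eigenlines of $n$ with eigenvalue $i$. If $c_1(L)=0$, a unit section of $L$ gives
a gauge transformation that makes $a$ diagonal. Since $\om$ is Diophantine, a
further diagonal transformation makes it constant, and so $a\in\cU$. It is
therefore enough to prove that a generic family contains no system with a smooth
invariant direction field and $c_1(L)\ne0$.

Let $\cZ$ be the set of pairs $(a,n)$, where $a$ is a system and $n$ is an
invariant direction field of class $C^4$ with $c_1(L)\ne0$. We give $\cZ$ the
topology of $C^4\times C^4$.

\begin{lemma}\label{l:cone}
For each $z_0\in\cZ$ there are a closed neighborhood $\mathcal V$ of $z_0$,
functions $f_1,f_2\in C^\infty(\T^k,\su)$ and a constant $C$ such that
$$
  |\lambda|\le C\,\|a'-a-\lambda_1f_1-\lambda_2f_2\|_{C^2}
$$
for all $(a,n),(a',n')\in\mathcal V$ and all $\lambda\in\R^2$.
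\end{lemma}

\begin{proof}
Let $z=(a,n)$ and $z'=(a',n')$ be close to $z_0$, and let $\Pi,\Pi'$ be the
orthogonal projections onto $L,L'$. For matrix-valued functions $F$, the formula
$PF=(1-\Pi)F\,\Pi'$ defines the orthogonal projection onto a line bundle
$\mathcal E\cong\mathrm{Hom}(L',L^\perp)$. Its Chern class is $-2c_1(L)$, which
is nonzero and independent of $z,z'$. The operators
$$
  (U_t\psi)(\theta)=A_t(\theta)^{-1}\,\psi(\theta+t\om)\,A'_t(\theta)
$$
form a unitary group on the $L^2$ sections of $\mathcal E$, with generator
$\mathcal D\psi=\dom\psi-a\psi+\psi a'$. From $\dom\Pi=[a,\Pi]$ and
$\dom\Pi'=[a',\Pi']$ one computes
\begin{equation}\label{cob}
  \mathcal D\big((1-\Pi)\Pi'\big)=P(a'-a)\,.
\end{equation}

{\it Decay of correlations.} Let $\nabla=P\circ d$ be the induced connection on
$\mathcal E$. Then $\mathcal D=\nabla_\om+i\varphi$ with a real function
$\varphi$. For $e\in\R^k$ we have $[\nabla_e,\mathcal D]=i\kappa$, where $\kappa$
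is a real function that depends continuously on $z,z'$ in the $C^2$ norm. By the
Chern--Weil formula, the mean $\bar\kappa$ of $\kappa$ is
$\pm2\pi\,c_1(\mathcal E)(e,\om)$, where $c_1(\mathcal E)$ is regarded as an
integer skew-symmetric form on $\R^k$. Since this form is nonzero and $\om$ is
nonresonant, we can fix $e$ with $\bar\kappa\ne0$. Integrating the commutator,
\begin{equation}\label{shear}
  \nabla_eU_t-U_t\nabla_e=i\kappa_tU_t\,,\qquad
  \kappa_t(\theta)=\int_0^t\kappa(\theta+u\om)\,du\,.
\end{equation}
For $z=z'=z_0$, $\kappa_t/t$ tends to $\bar\kappa$ uniformly. Hence there are a
neighborhood $\mathcal V$ and a time $t_0$ such that
$|\kappa_t|\ge|\bar\kappa t|/2$ and $\|\kappa_t\|_{C^2}\le C|t|$ for
$z,z'\in\mathcal V$ and $|t|\ge t_0$. For such $t$, and sections $\psi,\xi$ of
class $C^2$, (\ref{shear}) gives
$$
  \langle U_t\psi,\xi\rangle
  =-\langle U_t\psi,\nabla_e\xi_t\rangle-\langle U_t\nabla_e\psi,\xi_t\rangle\,,
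  \qquad \xi_t=i\xi/\kappa_t\,.
$$
Using this identity twice we obtain, uniformly in $z,z'\in\mathcal V$,
\begin{equation}\label{decay}
  |\langle U_t\psi,\xi\rangle|\le C(1+|t|)^{-2}\|\psi\|_{C^2}\|\xi\|_{C^2}\,.
\end{equation}

{\it The obstruction.} Let first $z=z'=z_0$, and take a nonzero section $\xi$ of
class $C^4$. The function $t\mapsto\langle U_t\xi,\xi\rangle$ is continuous,
integrable and nonzero, so its Fourier transform is nonzero on some interval.
Multiplying $\xi$ by $e^{2\pi im\cdot\theta}$ translates this transform by
$m\cdot\om$, and these numbers are dense in $\R$. We may therefore assume that
$I=\int_\R\langle U_t\xi,\xi\rangle\,dt\ne0$.

Keep this matrix-valued function $\xi$ fixed and define, for $z,z'\in\mathcal V$,
$$
  \cL_{z,z'}(f)=\int_\R\langle U_tPf,P\xi\rangle\,dt\,,\qquad
  f\in C^2(\T^k,\su)\,.
$$
By (\ref{decay}), $|\cL_{z,z'}(f)|\le C\|f\|_{C^2}$, and $\cL_{z,z'}(f)$ is
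continuous in $z,z'$ for each $f$. By (\ref{cob}) and (\ref{decay}),
$\cL_{z,z'}(a'-a)=0$.

When $z=z'=z_0$, every section $\psi$ of $\mathcal E$ equals $P(\psi-\psi^*)$,
and $\psi-\psi^*$ takes values in $\su$. Taking $\psi=\xi$ and $\psi=i\xi$, we
see that $\cL_{z_0,z_0}$ takes the values $I$ and $iI$. By density there are
smooth $f_1,f_2$ whose images under $\cL_{z_0,z_0}$ are independent over $\R$.
After shrinking $\mathcal V$ to a smaller closed neighborhood,
$|\cL_{z,z'}(\lambda_1f_1+\lambda_2f_2)|\ge|\lambda|/C$ for all
$z,z'\in\mathcal V$. Applying $\cL_{z,z'}$ to
$a'-a-\lambda_1f_1-\lambda_2f_2$ gives the claim.
\end{proof}

The space $\cZ$ is second countable, so it is covered by countably many
neighborhoods $\mathcal V$ as in Lemma~\ref{l:cone}. For one of them, and for an
integer $M$, let $\mathcal Y$ be the set of systems $a$ such that
$(a,n)\in\mathcal V$ for some $n$ whose derivatives up to order four are bounded
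by $M$ and are $M$-Lipschitz. By the Arzel\`a--Ascoli theorem, $\mathcal Y$ is
closed. These countably many sets contain all the systems that we have to avoid.

The families that do not meet $\mathcal Y$ form an open set. To see that this set
is dense, fix a family $(a_u)$ and consider the pairs
$(u,\lambda)\in[0,1]\times\R^2$ such that
$a_u+\lambda_1f_1+\lambda_2f_2\in\mathcal Y$. By Lemma~\ref{l:cone}, any two such
pairs satisfy
$$
  |\lambda'-\lambda|\le C\|a_{u'}-a_u\|_{C^2}\le C'|u'-u|\,.
$$
The values of $\lambda$ that occur thus form a Lipschitz image of a subset of
$[0,1]$, which has measure zero in $\R^2$. Hence there are arbitrarily small
$\lambda$ for which the family $a_u+\lambda_1f_1+\lambda_2f_2$ does not meet
$\mathcal Y$. Intersecting over all the sets $\mathcal Y$ gives the required
residual set. This completes the proof of Theorem~\ref{th2}.

\end{document}
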